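\documentclass[11pt,fleqn]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\newcommand{\av}[1]{\langle #1\rangle}
\begin{document}

\title{A metal-insulator transition in two-dimensional\\
spatially-correlated random magnetic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Electrons on the square lattice with independent random site energies
and a correlated random magnetic field of zero mean are generally
expected to be localized at all energies. We prove that this fails for
a stationary, mixing field whose distribution is invariant under flux
reversal and under the symmetries of the lattice. The field coincides
with the Gaussian-smoothed flux of earlier numerical studies on all but
an arbitrarily small fraction of the plaquettes, and its covariance
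decays with any prescribed power. At weak diagonal disorder the
spectrum is purely absolutely continuous in open energy windows. At
strong disorder it is pure point.

The energy $E=-1$ of the numerical studies can be placed in the
metallic phase for all box disorder of half-width $W\le0.7$. The
extended states are due to a sparse hierarchy of quantum Hall stripes
that is almost invisible in the covariance. The unmodified
Gaussian-smoothed model is not decided.
\end{abstract}

\section{Introduction}

Whether a static random magnetic field (RMF) of zero mean can
delocalize electrons in a plane is a question that goes back to Lee and
Fisher \cite{LF}. Field theory assigns the problem to the unitary class,
in which all states are localized \cite{AMW}. Network models \cite{LC}
and simulations with independent fluxes \cite{Fur} support this, apart
from the chiral point $E=0$, which diagonal disorder removes.

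For a spatially-correlated RMF with diagonal disorder, Sheng and Weng
reported a metal-insulator transition as a function of the disorder
strength \cite{SW}. Potempa and Schweitzer examined the level statistics
of the same model. They found a single scaling branch and concluded that
it has conventional unitary behavior \cite{PS}.

Rigorous work has so far pointed mostly the same way. Localization is
known at strong disorder \cite{AM} and, for several RMF models, near band
edges \cite{KNNN,EH}. At zero field a recent preprint obtains pure point
spectrum for box disorder of every strength \cite{OAI}. In a uniform
field, dynamical delocalization is known at one or more energies in each
Landau band, without a statement on the spectral type \cite{GKS}.
Ballistic motion occurs in an RMF that is constant along one direction,
in the absence of diagonal disorder \cite{LWW}. Absolutely continuous
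(a.c.) spectrum that survives diagonal disorder is known for edges of
Hall systems \cite{FGW,BW,BY}, which are not statistically homogeneous.
We know of no earlier ergodic nearest-neighbor Hamiltonian in two
dimensions that has independent disorder on every site and a.c.\ spectrum.

Here we construct one, and show that it has a disorder-driven Anderson
transition. Its field has the same symmetries as that of \cite{SW,PS}
and is as close to it as we please, both plaquette by plaquette and in
covariance. Hence the conclusion of \cite{PS} does not extend to all
correlated RMF, and it cannot be derived from symmetry, ergodicity and
the decay of the covariance.

The geometry was suggested by the interlocking thickened trees that
H\"aggstr\"om and Mester used in percolation theory \cite{HM}. The passage
from an index to a.c.\ spectrum is due to Asch, Bourget and Joye
\cite{ABJ}, and was applied to straight edges by Bols and Werner
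\cite{BW}. Indices of curved interfaces have been studied by Drouot and
Zhu \cite{DZ}. The new step is to place a protected channel inside a
stationary field with short-ranged covariance.

\section{Model with correlated random flux and sparse stripes}

On $\ell^2(\mathbb Z^2)$ we consider
\begin{equation}
(H\psi)(x)=\sum_{y:\,|y-x|=1}e^{i\theta_{xy}}\psi(y)+v_x\psi(x),
\qquad \theta_{yx}=-\theta_{xy}.
\end{equation}
The phases add up to the flux $\phi(m)$ around each plaquette $m$.
Plaquettes are identified with their centers, and one center is taken as
the origin for distances $|m|$. The site energies $v_x$ are independent,
uniform in $[-W,W]$, and independent of the flux. The field of
\cite{SW,PS} is
\begin{equation}\label{phi0}
\phi_0(m)=\frac{4h_0}{l_c^2}\sum_n R_n\,e^{-|m-n|^2/l_c^2},
\end{equation}
with independent $R_n$ uniform in $[-1,1]$.

Fix $\beta\in(0,\pi)$. Let $H_{\pm\beta}$ be the Harper operator, with
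constant flux $\pm\beta$ and $v=0$. The two operators are complex
conjugates and have the same spectrum $\Sigma_\beta$. Our energy window is
\begin{equation}
I_W=\{E:\ \min\Sigma_\beta<E<\max\Sigma_\beta,\
\dist(E,\Sigma_\beta)>W\}.
\end{equation}

We overwrite $\phi_0$ by stripes with flux $\pm\beta$. Fix an odd
integer $M$. The cross section of a stripe consists of $2^M$ equal
\emph{lanes} with Thue--Morse signs: for $0\le s<1$ let $p(s)=+1$ or $-1$
according as the binary digit sum of $\lfloor2^Ms\rfloor$ is even or odd,
and let $p(s)=0$ for $s\ge1$. Since $M$ is odd, the first and last lanes
have opposite signs. Stripes come in levels $k\ge k_0$, with spacing,
width and area fraction set by
\begin{equation}
L_k=2^{k^2},\qquad w_k=L_k^{1/(2M+3)},\qquad \varepsilon_k=w_k/L_k .
\end{equation}

For every level $k$ and plaquette $z$ we draw four independent labels,
independently of everything else:
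a rank, uniform in $[0,1]$; a phase $u$, uniform in $[0,1)$; a fair sign
$\tau=\pm1$; and a vector $\kappa\in\mathbb R^2$ with a fixed smooth
radial density supported in $1\le|\kappa|\le2$.
Let $z_k(m)$ be the plaquette of lowest level-$k$ rank in the square of
half-side $L_{k+2}$ centered at $m$. With the labels of $z=z_k(m)$ put
\begin{equation}\label{sigma}
\sigma_k(m)=\tau\,
p\bigl(\varepsilon_k^{-1}\{\kappa\cdot(m-z)/L_k+u\}\bigr),
\end{equation}
where $\{\cdot\}$ is the fractional part. Thus the plane is divided into
large patches, each carrying parallel stripes in a random direction.
Since $\mathbb P(\sigma_k(m)\ne0)=\varepsilon_k$ is summable, only finitely
many levels are present at any plaquette. The highest one determines the
flux:
\begin{equation}\label{phi}
\phi(m)=\phi_0(m)\,\mathbf 1\{\sigma_k(m)=0\ \forall k\}
+\beta\sum_{k\ge k_0}\sigma_k(m)\,\mathbf 1\{\sigma_j(m)=0\ \forall j>k\}.
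\end{equation}

\section{Results and discussion}

\begin{theorem}
Let $h_0\ge0$, $l_c>0$, $\beta\in(0,\pi)$, $a>0$ and $\eta>0$. Choose an
odd $M$ with $2M+1\ge a$, and then $k_0$ sufficiently large.
\begin{enumerate}
\item[(a)] The field $\phi$ is stationary and mixing. Its distribution is
invariant under the symmetries of the lattice and under $\phi\to-\phi$,
so that $\av{\phi(m)}=0$. Moreover
$\mathbb P(\phi(m)\ne\phi_0(m))\le\eta$ and
\[
\bigl|\av{\phi(m)\phi(m')}-\av{\phi_0(m)\phi_0(m')}\bigr|
\le\eta\,(1+|m-m'|)^{-a}.
\]
\item[(b)] For almost every $\phi$, every $W\ge0$ and \emph{every} real
potential with $\sup_x|v_x|\le W$, the operator $H$ has a.c.\ spectrum of
multiplicity at least two at almost every energy in $I_W$.
\item[(c)] For box disorder with any fixed $W>0$, almost surely $I_W$ lies
in the spectrum of $H$, and the spectrum there is purely a.c.
\item[(d)] For $W>36$, almost surely $H$ has pure point spectrum with
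exponentially decaying eigenfunctions.
\end{enumerate}
\end{theorem}

As an example take $\beta=4\pi/5$. By Chambers' relation \cite{Cha},
$\Sigma_\beta=\{E:|P(E)|\le4\}$ with
\[
P(E)=E^5-10E^3+(15-10\cos\beta)E .
\]
The coefficients follow from the diagonal moments $4$ and
$28+8\cos\beta$ of $H_\beta^2$ and $H_\beta^4$. The odd polynomial $P$ is
concave on $[0,\sqrt3]$, with $P(0.3)>6$ and $P(1.7)>4.3$, while $0$ and
$-2$ belong to $\Sigma_\beta$. So a bounded gap contains $[-1.7,-0.3]$, and
the Fermi energy $E=-1$ of \cite{SW,PS} lies in $I_W$ for all $W\le0.7$.
The background may have their parameters $h_0=1$, $l_c=5$.

One can also make the window fill almost the whole band. For
$\beta=2\pi/Q$ the set $\Sigma_\beta$ consists of at most $Q$ intervals of
total length below $8e/Q$ \cite{Last94}, and its extreme points tend to
$\pm4$ as $Q\to\infty$. For large $Q$ and then small $W$, the window $I_W$
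covers any prescribed fraction less than one of $[-4,4]$.

\medskip\noindent\emph{Statistics of the field.}
We begin with (a). The field is a translation-covariant function of
independent, identically distributed labels, hence stationary and
mixing. The symmetries follow from those of the labels and of $\phi_0$.
The probability that a given plaquette is overwritten is at most
$\sum_{k\ge k_0}\varepsilon_k$, which is small for large $k_0$.

Reversing all signs $\tau$ of one level reverses one term of
(\ref{phi}) and leaves the others unchanged. The terms are therefore
uncorrelated. By independence of the levels,
\begin{equation}\label{cov}
\av{\phi(m)\phi(m')}=b\,\av{\phi_0(m)\phi_0(m')}
+\beta^2\sum_k b_k\av{\sigma_k(m)\sigma_k(m')},
\end{equation}
where $b,b_k\in[0,1]$ are the probabilities that the relevant stripes
miss both plaquettes, and $1-b\le2\sum_k\varepsilon_k$.

The Fourier transform of the cross section factorizes,
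\[
\int_0^1p(s)e^{-i\omega s}ds
=\int_0^{2^{-M}}\!\!e^{-i\omega s}ds\ \prod_{l=1}^M
\bigl(1-e^{-i\omega2^{-l}}\bigr),
\]
so its modulus is at most $|\omega|^M$. The periodic function
$p(\{s\}/\varepsilon_k)$ thus has Fourier coefficients
$|c_j|\le\varepsilon_k(2\pi|j|\varepsilon_k)^M$, with $c_0=0$.
Condition on the ranks. If $z_k(m)\ne z_k(m')$, the independent signs make
the average of $\sigma_k(m)\sigma_k(m')$ vanish. Otherwise this average is
$\sum_j|c_j|^2\av{e^{2\pi ij\kappa\cdot(m-m')/L_k}}$. The density of
$\kappa$ is smooth and compactly supported, so for $r=|m-m'|>0$
\[
|\av{\sigma_k(m)\sigma_k(m')}|
\le C\varepsilon_k^{2M+2}\sum_{j\ge1}
\frac{j^{2M}}{(1+jr/L_k)^{2M+2}}
\le C'\varepsilon_k^{2M+2}\Bigl(\frac{L_k}{r}\Bigr)^{2M+1}
=\frac{C'}{w_k\,r^{2M+1}} .
\]
The constants do not depend on $k$. For $r=0$ the average is
$\varepsilon_k$. The series $\sum1/w_k$ converges, and the covariance of
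$\phi_0$ is $O(e^{-r^2/2l_c^2})$. So (\ref{cov}) gives (a) for large $k_0$.

\medskip\noindent\emph{Two corridors to infinity.}
The proof of (b) uses a single geometric property of the field. A
\emph{path} is a sequence of plaquettes in which consecutive ones share an
edge.

\begin{lemma}\label{corr}
Almost surely there are $c,\delta>0$ and two disjoint infinite
self-avoiding paths $\Gamma_+$, $\Gamma_-$ such that $\phi=\pm\beta$ within
distance $c|m|^\delta$ of every $m\in\Gamma_\pm$.
\end{lemma}

\begin{proof}
Let $B_k$ be the disk of radius $D_k=10k^2L_{k+1}$ about the origin. Use
(\ref{sigma}) with the fixed plaquette $z=z_k(0)$ to define an exactly
periodic stripe pattern $\tilde\sigma_k$ on $\mathbb R^2$, and call its
vector $\kappa_k$. Consider the events
\begin{enumerate}
\item[(i)] $\sigma_k=\tilde\sigma_k$ on the plaquettes in $B_k$;
\item[(ii)] $\tilde\sigma_k=0$ on $B_{k-2}$;
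\item[(iii)] the sine of the angle between $\kappa_k$ and $\kappa_{k+1}$
is at least $k^{-2}$ in modulus.
\end{enumerate}
Event (i) holds if the lowest rank in the centered square of half-side
$L_{k+2}+D_k$ is attained in the one of half-side $L_{k+2}-D_k$. It fails
with probability $O(D_k/L_{k+2})$. Because $u$ is uniform, (ii) fails with
probability at most $\varepsilon_k+4D_{k-2}/L_k$. Event (iii) fails with
probability $O(k^{-2})$. All three bounds are summable, so almost surely
(i)--(iii) hold for all large $k$. We consider only such $k$.

By (ii) the origin lies in the empty band $S_k$ between two consecutive
stripes of $\tilde\sigma_k$. This band is bordered by the last lane of one
stripe and the first lane of the next, hence by one positive and one
negative lane. Let $\ell_k^\pm$ be their center lines. The distance of
these lines from the origin lies between $D_{k-2}$ and $L_k$. Each lane
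contains the $\lambda_k$-neighborhood of its center line, where
$\lambda_k=2^{-M-3}w_k$.

Let $a_k^\pm$ be the intersection of $\ell_k^\pm$ and $\ell_{k+1}^\pm$.
By (iii), $|a_k^\pm|\le2k^2L_{k+1}$. We claim that $\phi=+\beta$ on the
$\lambda_k$-neighborhood $A$ of the segment
$[a_{k-1}^+,a_k^+]\subset\ell_k^+$. Since $A\subset B_k$, we have
$\sigma_k=+1$ on $A$ by (i), and $\sigma_j=0$ on $A$ for all $j\ge k+2$ by
(i) and (ii).

It remains to check level $k+1$. The disk of radius $\lambda_k$ about
$a_{k-1}^+$ lies in $B_{k-1}$, hence in $S_{k+1}$. The disk of the same
radius about $a_k^+$ lies in the positive lane bordering $S_{k+1}$. The
union of this lane and $S_{k+1}$ is convex, so it contains $A$. Thus
$\sigma_{k+1}\in\{0,+1\}$ on $A$, which proves the claim. The negative sign
is treated in the same way.

The segments of each sign form a polygonal line that tends to infinity.
Follow it by a path of plaquettes and erase the loops. Along the $k$th
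segment, $|m|\le L_k^2$ for large $k$, and the flux is constant within
distance $\lambda_k-2$. This gives the lemma with $\delta=1/(4M+6)$. The
two paths are disjoint because their fluxes differ.
\end{proof}

\medskip\noindent\emph{A conserved current.}
Until (b) is proved, the argument is deterministic, with
$\sup|v_x|\le W$. Fix an open interval $K$ whose closure lies in $I_W$. Let
$g$ be smooth, equal to $0$ to the left of $K$ and to $1$ to the right of
$K$, with $g'>0$ on $K$. Set
\[
U=e^{2\pi ig(H)}=1+f(H),\qquad f=e^{2\pi ig}-1 .
\]
The function $f$ is smooth and vanishes outside $K$. The operators
$H_{\pm\beta}+v$ have no spectrum in $I_W$, so
\begin{equation}\label{gap}
f(H_{\pm\beta}+v)=0 .
\end{equation}

We use the flow of a unitary matrix in the sense of Kitaev \cite{Kit}. For
sites $y,x$, take the lattice route from $y$ to $x$ that runs first
horizontally and then vertically. Let $\pi_{yx}(e)\in\{0,\pm1\}$ be its
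signed number of passages through the oriented edge $e$, and define
\[
j(e)=\sum_{x,y}|U_{xy}|^2\,\pi_{yx}(e),\qquad
J(e)=\sum_{x,y}|U_{xy}|\,|\pi_{yx}(e)| .
\]
Both quantities are gauge invariant, and $|j(e)|\le J(e)$.

\begin{lemma}\label{loc}
The function $J$ is bounded and $j$ is divergence free. Let $e$ be an edge
of the plaquette $m$. For every $N$ there is a constant $C_N$, depending
only on $N,g,W$, such that:
\begin{enumerate}
\item[(i)] changing the flux at distances greater than $d$ from $m$
changes $j(e)$ by at most $C_N(1+d)^{-N}$;
\item[(ii)] if the flux is constantly $\beta$, or constantly $-\beta$,
within distance $d$ of $m$, then $J(e)\le C_N(1+d)^{-N}$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $[-4-W,4+W]$ the function $f$ is approximated by polynomials of degree
$n$ with error $O(n^{-N})$ for every $N$. Since $H$ has range one,
$|f(H)_{xy}|\le C_N(1+|x-y|)^{-N}$. For a given difference $x-y$, at most
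$|x-y|_1$ routes use $e$. So $J$ is bounded. The divergence of $j$ at a
site $z$ is $\sum_x|U_{xz}|^2-\sum_y|U_{zy}|^2=0$.

Suppose that two Hamiltonians $H,H'$ with the same potential have the same
flux within distance $d$ of $m$, with $d$ large. After a gauge
transformation they coincide on the square of half-side $d/2$ about $m$.
Polynomials of degree at most $d/8$ then show that
$f(H)_{xy}-f(H')_{xy}=O(d^{-N})$ for $x,y$ within distance $d/4$ of $m$.
There are $O(d^4)$ such pairs. Every other pair whose route uses $e$ has
$|x-y|\ge d/4-1$, and these pairs contribute $O(d^{-N})$ in total. As $N$
is arbitrary, (i) follows. For (ii) take $H'=H_{\pm\beta}+v$ and use
(\ref{gap}).
\end{proof}

For an oriented path $\gamma$, let $F(\gamma)$ be the sum of $j(e)$ over
the edges that it crosses, each oriented from the right of $\gamma$ to its
left. Since $j$ is divergence free, the flow across a finite path depends
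only on its endpoints $m,m'$. We denote it by $F(m,m')$.

A doubly infinite self-avoiding path $\Gamma$ divides the sites into two
sets. Let $\chi$ be the indicator function of the left one. Summing
$\pi_{yx}(e)$ over the edges crossed by $\Gamma$ gives $\chi(x)-\chi(y)$.
Suppose that $\sum_{e\in\Gamma}J(e)<\infty$. Then the matrix elements of
$[\chi,U]$ are absolutely summable, so $[\chi,U]$ is trace class, and
\begin{equation}\label{index}
F(\Gamma)=\sum_{x,y}|U_{xy}|^2\bigl(\chi(x)-\chi(y)\bigr)
=\tr(U^*\chi U-\chi)\in\mathbb Z .
\end{equation}
Here we used that a trace class difference of two projections has integer
trace \cite{ASS}.

We first evaluate (\ref{index}) for a \emph{straight interface}, where the
flux is $+\beta$ on one side of a horizontal or vertical lattice line and
$-\beta$ on the other. The next lemma is the known edge form of the Hall
quantization \cite{TKNN,Hat,KRS}. We include a proof.

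\begin{lemma}\label{straight}
For a straight interface, let $\Gamma$ be a straight path perpendicular to
it, directed from the negative to the positive side. Then $F(\Gamma)=\nu$,
where $\nu$ is a nonzero even integer. It depends neither on $v$ nor on the
positions of the interface and the path.
\end{lemma}

\begin{proof}
Lemma~\ref{loc}(ii) shows that (\ref{index}) applies. Replace $v$ by $tv$,
$0\le t\le1$. By dominated convergence the integer (\ref{index}) is
continuous in $t$, hence constant. So we may take $v=0$. Translations and
rotations by $\pi/2$ then identify all positions and orientations.

Take the interface horizontal. In the Landau gauge, Fourier
transformation along it reduces $H$ to the operators
\[
(h_q\psi)(y)=\psi(y+1)+\psi(y-1)+2\cos(q+\beta|y|)\psi(y)
\quad\text{on }\ell^2(\mathbb Z).
\]
Write $U_q=e^{2\pi ig(h_q)}=\sum_sU^{(s)}e^{-iqs}$. The estimates in the
proof of Lemma~\ref{loc} show that $U_q-1$ is trace class and smooth in
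$q$. By Parseval's identity,
\[
\pm\nu=\sum_{s\ne0}s\,\|U^{(s)}\|_{\rm HS}^2
=\frac{i}{2\pi}\int_0^{2\pi}\tr(U_q^*\partial_qU_q)\,dq .
\]
Up to sign, this is the winding number of $\det U_q$.

Turn off the two bonds at $y=0$ continuously. The spectrum of the
whole-line operator with potential $2\cos(q+\beta y)$ lies in
$\Sigma_\beta$. Comparison with it by polynomial approximation shows that
the matrix elements of $U_q-1$ decay faster than any power of $|y|+|y'|$,
uniformly during the deformation. The determinant is therefore continuous,
and its winding number does not change. At the end we have an isolated
site, which contributes no winding, and two copies of the restriction
$h_q^+$ of $h_q$ to $y\ge1$. Thus $\nu=\pm2n$, where
\[
\det e^{2\pi ig(h_q^+)}=e^{2\pi i\Theta(q)},\qquad
\Theta(q+2\pi)=\Theta(q)+n,
\]
with a continuous real function $\Theta$ and an integer $n$.

Deleting the first site turns $h_q^+$ into $h_{q+\beta}^+$. By polynomial
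approximation again, $g(h_q^+)-0\oplus g(h_{q+\beta}^+)$ is trace class,
with a continuous trace $\xi(q)$. The identity
$\det(e^Ae^{-B})=e^{\tr(A-B)}$ shows that
$\xi(q)+\Theta(q+\beta)-\Theta(q)$ is an integer, and by continuity it is
constant. Average it over $q$. The difference of the $\Theta$'s gives
$n\beta/2\pi$. The diagonal sum defining $\xi$ telescopes and gives
\[
\lim_{Y\to\infty}\frac1{2\pi}\int_0^{2\pi}g(h_q^+)_{YY}\,dq
=g(H_\beta)_{xx}.
\]
Now $g(H_\beta)$ is the spectral projection above a bounded gap. It is
neither $0$ nor $1$, and its diagonal is constant. So
$0<g(H_\beta)_{xx}<1$. Since $g(H_\beta)_{xx}+n\beta/2\pi$ is an integer,
$n\ne0$.
\end{proof}

We return to the field (\ref{phi}). Join $\Gamma_-$ to $\Gamma_+$ by a
shortest path, and discard their initial pieces up to the junctions. This
gives a doubly infinite self-avoiding path $\Gamma$, directed from the
negative to the positive end. By Lemmas~\ref{corr} and \ref{loc},
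\[
\sum_{e\in\Gamma}J(e)\le C+C_N\sum_m(1+c|m|^\delta)^{-N}<\infty
\qquad\text{for }N>2/\delta .
\]
So (\ref{index}) applies to $\Gamma$.

\begin{lemma}\label{curved}
For this path, $F(\Gamma)=\nu$.
\end{lemma}

\begin{proof}
For large $r$, let $m_\pm$ be the last plaquette of $\Gamma_\pm$ with
$|m_\pm|\le r$. Then $F(m_-,m_+)\to F(\Gamma)$ as $r\to\infty$. Put
$d=c(r-1)^\delta/10$. The flux is $\pm\beta$ within distance $10d$ of
$m_\pm$, so $|m_+-m_-|\ge20d-2$. Hence some horizontal or vertical lattice
line separates $m_+$ from $m_-$ at distance more than $5d$ from both. Let
$\phi^s$ be the straight interface along this line, positive on the side
of $m_+$. Then $\phi^s=\phi$ within distance $4d$ of $m_\pm$.

Define a third flux $\phi'$, equal to $\phi$ to the left of the straight
line through $m_-$ and $m_+$, and equal to $\phi^s$ elsewhere. Keep the
same potential, and write $F^s$ and $F'$ for the corresponding flows.
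Erect a rectangle of height $2d$ on each side of the segment $[m_-,m_+]$.
Let $\gamma_L$ and $\gamma_R$ be paths from $m_-$ to $m_+$ that follow the
other three sides of the left and the right rectangle. They have length
$O(r)$.

Within distance $d$ of $\gamma_L$ we have $\phi'=\phi$, and within distance
$d$ of $\gamma_R$ we have $\phi'=\phi^s$. Since
$F'(\gamma_L)=F'(\gamma_R)$, Lemma~\ref{loc}(i) gives
\[
F(m_-,m_+)=F^s(m_-,m_+)+O(rd^{-N}).
\]
Compute $F^s(m_-,m_+)$ along a path that runs first parallel and then
perpendicular to the interface. By Lemma~\ref{loc}(ii) the first part
contributes $O(rd^{-N})$, and the second differs from a complete
perpendicular path by $O(d^{-N})$. Lemma~\ref{straight} now gives
$F(m_-,m_+)=\nu+O(rd^{-N})$. Take $N>1/\delta$ and let $r\to\infty$.
\end{proof}

\medskip\noindent\emph{Extended states.}
We have shown that $U^*\chi U-\chi$ is trace class with trace $\nu$, where
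$|\nu|\ge2$. By \cite{ABJ}, $U$ then differs by a trace class operator from
a unitary that has a bilateral shift of multiplicity $|\nu|$ as a direct
summand.

We recall the reason. The compressions of $U$ to the ranges of $\chi$ and
$1-\chi$ are unitary up to trace class, and have opposite Fredholm indices
$\pm\nu$. By polar decomposition they are trace class perturbations of an
isometry and a co-isometry, each of defect $|\nu|$. The Wold decomposition
supplies a forward and a backward unilateral shift, and a finite rank term
joins them.

Unitaries with a trace class difference have unitarily equivalent a.c.\
parts \cite{BK}. So $U$ has a.c.\ spectrum of multiplicity at least $|\nu|$
almost everywhere on the circle. The function $e^{2\pi ig}$ equals $1$
outside $K$ and maps $K$ diffeomorphically onto the rest of the circle.
Hence $H$ has a.c.\ spectrum of multiplicity at least $|\nu|$ almost
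everywhere in $K$. Countably many intervals $K$ cover $I_W$, and (b)
follows.

For (c) we must exclude localized states in the regions between the
stripes, and singular spectrum in general. The argument is that of
Jak\v si\'c and Last \cite{JL}. Fix a field for which (b) holds, and let
$G(z)=(H-z)^{-1}$. For each potential and almost every $E$, all the limits
$G_{xy}=G_{xy}(E+i0)$ exist and are finite. They are nonzero for neighbors
$x,y$, because $G_{xy}(z)\sim-H_{xy}/z^2$ is a nonzero function of
Nevanlinna class. Call such a pair $(v,E)$ regular.

Suppose that at a regular pair $\im G_{xx}>0$ and $\im G_{yy}=0$ for two
neighbors. The matrix $\im G=(G-G^*)/2i$ is positive semidefinite, so its
$xy$ entry vanishes too. Adding $t\ne0$ to $v_x$ replaces $\im G$ by
$T(\im G)T^*$, where
\[
T=1-\frac{t}{1+tG_{xx}}\,G\,|x\rangle\langle x| .
\]
The new $yy$ entry is $|tG_{yx}/(1+tG_{xx})|^2\im G_{xx}>0$. So, with $E$
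and the other site energies fixed, the supposed situation occurs for at
most one value of $v_x$. By Fubini's theorem it has measure zero in
$(v,E)$.

By (b), for almost every $E\in I_W$ some site has $\im G_{xx}>0$. The
lattice is connected. Therefore, almost surely, $\im G_{xx}>0$ for all $x$
and almost all $E\in I_W$.

Now write $1/G_{xx}(z)=v_x-s_x(z)$, where $s_x$ does not depend on $v_x$.
Let $Z_x$ be the set of $E\in I_W$ at which $s_x(E+i0)$ exists and is real.
We have just shown that $Z_x$ almost surely has Lebesgue measure zero. In
$I_W$, the singular part of the spectral measure $\mu_x$ of the site $x$ is
carried by $Z_x$, since it is carried by the energies where
$\im G_{xx}=\infty$. The set $Z_x$ does not depend on $v_x$, so spectral
averaging \cite{SiWo} gives
\[
\int_{\mathbb R}\mu_x(Z_x)\,dv_x=|Z_x|=0 .
\]
Thus almost surely no $\mu_x$ has a singular part in $I_W$. This proves (c).

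Part (d) is the fractional moment theorem \cite{AM,AW}, applied at fixed
flux. The expansion of $G_{xy}$ in self-avoiding walks $\omega$ from $x$ to
$y$ uses only the modulus of the hopping, and gives
\[
\av{|G_{xy}(z)|^{1/2}}\le\sum_{\omega}\bigl(2/\sqrt W\bigr)^{|\omega|+1}
\]
uniformly in nonreal $z$ \cite{Sch}. At most $4\cdot3^{n-1}$ such walks of
length $n$ start at $x$, so the sum decays exponentially in $|x-y|$ for
$W>36$. Exponential decay of this moment implies almost sure pure point
spectrum with exponentially decaying eigenfunctions \cite{AM,AW}. The proof
of the theorem is complete.

\medskip
The metallic states found here are extended in the spectral sense, and they
occupy whole intervals of energy. This differs from the isolated critical
energies expected in a uniform field. Since $\mu_x$ has an a.c.\ component,
the time-averaged mean square displacement of an electron started at $x$
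grows at least linearly in time \cite{Last96}.

The mechanism can be compared with the network picture of an RMF \cite{LC},
in which electrons travel along the walls between regions of opposite Hall
conductance. There the walls meet at junctions of bounded size on every
scale, and the repeated scattering is expected to localize the electrons.
In our field a wall runs to infinity between two insulating corridors. The
corridors widen fast enough for the total tunneling through them to be
finite, so the wall cannot lose its net chirality.

Two limitations should be stated. First, the theorem neither confirms nor
refutes the numerical conclusion of \cite{PS} for the field (\ref{phi0})
itself. The stripes are rare, and their long-range order resides in
correlation functions other than the covariance. Indeed, by (a), an
$L\times L$ sample of our field is identical to one of (\ref{phi0}) with
probability at least $1-\eta L^2$. For small $\eta$, level statistics at a
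given system size cannot tell the two ensembles apart. Second, we establish
the metallic and the insulating phase, but do not locate the critical
disorder between them. The bounds $0.7$ and $36$ are not optimized.

\end{document}
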